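\documentclass{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm,a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{propo}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lem]{Remark}

\newcommand\GL{{\mathrm{GL}}}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\V{{\mathbb V}}
\newcommand\PP{{\mathbb P}}
\newcommand\cB{{\mathcal B}}
\newcommand\cT{{\mathcal T}}
\newcommand\cP{{\mathcal P}}
\newcommand\cO{{\mathcal O}}
\newcommand\cA{{\mathcal A}}
\newcommand\Mb{\overline{\mathcal M}}
\newcommand\Fb{\overline{\mathbb F}}
\newcommand\Ig{{\mathrm{Ig}}}
\newcommand\ns{{\mathrm{ns}}}
\newcommand\sw{{\mathrm{sw}}}
\newcommand\Nrd{\operatorname{Nrd}}
\newcommand\pD{{\mathfrak p}_D}

\title{Semistable reduction of modular curves associated with arbitrary subgroups in prime power level}
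\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe the stable reduction at $p$ of the modular curves attached to all open subgroups of $\GL_2(\Z_p)$ (with a rigidifying level structure prime to $p$), for every prime $p$, including $2$. The description comprises the irreducible components, the dual graph and the local equation of every singularity. For non-split Cartan subgroups of odd level $p^n$ and their normalizers we obtain closed formulas and the smallest field of stable reduction. For $p\ge5$ we also treat the coarse curves $X_\ns(p^n)$ and $X_\ns^+(p^n)$.

\medskip
AMS 2020 Mathematics Subject Classification 11G18 (primary), 11G20, 14G22, 14G35 (secondary).
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$. Most arithmetic uses of a modular curve at $p$ call for three pieces of information on its stable model: the components of the special fibre, the graph recording how they meet, and the local equation $xy=a$ of each node. We call $v(a)$ the \emph{width} of the node, where $v(p)=1$. Over a field of ramification index $e$ on which the model is defined, the \emph{thickness} of the node is $e\,v(a)$. These data were found for $X_0(p)$ by Deligne and Rapoport~\cite{DR}, for $X_0(p^2)$ by Edixhoven~\cite{Ed}, and for $X_0(p^3)$ and $X_0(p^4)$ by McMurdy--Coleman~\cite{MC} and Tsushima~\cite{Ts}. Edixhoven and Parent~\cite{EP} obtained them for the maximal subgroups of $\GL_2(\F_p)$, the main case being $X_\ns^+(p)$. Their construction rests on a tame base change, which is no longer available in level $p^2$, and they leave open the problem of finding graphs and thicknesses in higher level.

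Two general results bear on that problem. For odd $p$, Weinstein~\cite{We} found the components in every level, up to inseparable maps, together with a tree whose quotients are the dual graphs. As he points out, his method does not give the widths. For $p\ge5$, Helminck~\cite{He} computed the widths on the part of the graph which carries its loops. He lists the widths on the remaining trees as missing, and these trees are what is needed in~\cite{BCD} to compute Arakelov invariants of $X_0(p^r)$ for $r\ge5$. For $p=2$, Imai and Tsushima~\cite{IT} treated level $\Gamma_1(8)$ and met a configuration with no counterpart at odd primes.

Here we solve the problem for \emph{every prime and every subgroup} (Theorem~\ref{main}). We write down one metric tree $\cT$, with an action of $S=\SL_2(\Q_p)$ and a curve at each vertex. Above a supersingular point, the graph in level $H$ is read off from $H\backslash\cT$, and an edge $e$ gives a node of width
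\[
\mathrm{length}(e)/[S_e:H_e].
\]
For odd $p$ the underlying tree and curves are Weinstein's, and the lengths on the Bruhat--Tits subtree agree with Helminck's. For $p=2$ the tree carries an infinite sequence of additional ``twigs'', the first of which is the one seen in~\cite{IT}. In Section~\ref{Cartan} we deduce the extension to all levels $p^n$ of the theorems of~\cite{EP} on non-split Cartan curves.

Our method is to divide the supersingular tube of infinite level by the unipotent subgroup of $S$. The quotient is a punctured perfectoid disc, so after tilting we are studying cyclic covers of a disc in characteristic $p$. Leading terms suffice when $p$ is odd (Section~\ref{tube}). When $p=2$ they sometimes cancel, and we then follow the zeros of Kato's refined Swan conductor (Section~\ref{two}), a technique familiar from the lifting problem for cyclic covers~\cite{OW}. We use Weinstein's equation for the tube, but not his semistable covering, nor the Langlands correspondence.

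Two things are done only for non-split Cartan curves: the determination of the smallest field of stable reduction, and the explicit removal of the auxiliary level structure. See Remark~\ref{stable} for coarse curves in general.

\section{Stable model for full level $p^n$ structure and its quotients}

\subsection{Katz--Mazur's model and its supersingular tubes}

Let $C$ be a complete algebraically closed extension of $\Q_p$ with residue field $\Fb_p$. Enlarging $C$ does not affect stable models, so we assume that its value group is $\mathbb R$ and that its tilt $C^\flat$ is spherically complete. Analytic spaces are taken in the sense of Berkovich. The \emph{residue curve} $C_y$ of a non-classical point $y$ is the smooth projective curve whose function field is, up to purely inseparable extension, the residue field of $\mathcal H(y)$. It is defined up to a Frobenius twist, which is harmless because our equations are all defined over $\F_p$.

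Let $\cP$ be a representable moduli problem, finite \'etale over $(\mathrm{Ell})_{\Z_p}$, and let $X_n=\Mb(\cP,[\Gamma(p^n)]^{\mathrm{can}})$ over $\Z_p[\zeta_{p^n}]$. By~\cite[13.7.6]{KM} its special fibre is a reduced union of smooth Igusa curves $\Mb(\cP,\Ig(p^n))$, indexed by the lines $\ell\in\PP^1(\Z/p^n\Z)$. They all pass through each supersingular point and meet nowhere else. The stabilizer of $\ell$ acts on its Igusa curve through its action on $(\Z/p^n\Z)^2/\ell$. We write $\Gamma(p^n)$ for the principal congruence subgroup of $\SL_2(\Z_p)$, and for $\Gamma(p^n)\subseteq H\subseteq\SL_2(\Z_p)$ we put $X_H=X_{n,C}/H$. Over $C$, the curve attached to $\cP$ and to any open subgroup of $\GL_2(\Z_p)$ is a disjoint union of such $X_H$.

Let $D$ be the quaternion division algebra over $\Q_p$, with maximal ideal $\pD$, conjugation $d\mapsto\bar d$ and valuation $v_D=v\circ\Nrd$. Put
\[
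G=\{(g,d)\in\GL_2(\Q_p)\times D^\times:\det g=\Nrd d\},\qquad S=\SL_2(\Q_p)\subset G,\qquad
\tau(c)=\begin{pmatrix}1&c\\0&1\end{pmatrix}.
\]
The tubes of a supersingular point in the $X_{n,C}$ form a connected component of the Lubin--Tate tower. Their limit is a perfectoid space $Y$ with an action of $G$, and the tube in $X_H$ is $Y/H$. The Gross--Hopkins period map $\varpi\colon Y\to\PP^1$ is a pro-\'etale $S$-torsor, equivariant for an action of $D^\times$ by homographies (\cite{GH}, \cite[\S2]{We}, \cite[\S6]{SW}).

\subsection{A metric tree}
\label{tree}

Call $\alpha\in D$ \emph{reduced} if it is a uniformizer, or a unit with residue outside $\F_p$. It generates the ring of integers of a quadratic field $L$. Let $q$ be the cardinality of the residue field of $L$ and let $v_L$ be the normalized valuation of $L$, extended to $D$. Put
\[
\eta=\alpha-\bar\alpha,\qquad b=v_L(\eta/\alpha).
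\]
Thus $b=0$ unless $p=2$ and $L$ is ramified, in which case $b\in\{1,2\}$. Choose one $\alpha$ for each quadratic extension $L$, and identify $\Q_p^2$ with $L$ through the basis $(1,\alpha)$. For an integer $m\ge1$, let $G_m$ be the set of $(g,d)\in G$ for which $\xi(\lambda)=d\,g^{-1}(\lambda)-\lambda$ satisfies
\begin{equation}\label{Gm}
v_L(\xi(1))\ge m/2,\qquad v_L\bigl(\xi(\alpha)-\bar\alpha\xi(1)\bigr)\ge m+v_L(\alpha),
\end{equation}
and let $S_m=G_m\cap S$. We build $\cT$ in the following steps. That they are consistent, and in particular that $G_m$ is a group, is part of Theorem~\ref{tower}.

\paragraph{The Bruhat--Tits tree.} Start from the tree $\cB$ of $\GL_2(\Q_p)$, with base vertex $o=[\Z_p^2]$, and give its edges the length $(p-1)/(p+1)$.

\paragraph{Rays.} For each $L$, let $y_0$ be the point of $\cB$ fixed by $L^\times$. It is $o$ if $L$ is unramified, and the midpoint of an edge otherwise. Attach at $y_0$ a half-line $(y_m)_{m\in\mathbb R_{\ge0}}$ together with all its $G$-translates, in such a way that $y_m$ has stabilizer $G_{\lceil m\rceil}$ for $m>0$. We call $m$ the \emph{depth} and $y_0$ the \emph{foot} of $y_m$. For integral $m\ge1$,
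\begin{equation}\label{lengths}
\mathrm{length}\,[y_{m-1},y_m]=
\begin{cases}
1/(p+1)& L\text{ unramified, $m$ odd},\\
p/(p+1)& L\text{ unramified, $m$ even},\\
1/4& L\text{ ramified},
\end{cases}
\end{equation}
and length is proportional to depth within each of these segments. For odd $p$ this completes the definition.

\paragraph{Gluing, for $p=2$.} Translating a ramified ray by an element $(g,d)$ which fixes its foot gives a ray, to which we assign the uniformizer $\phi(\alpha)\phi(1)^{-1}$ of $D$, where $\phi(\lambda)=d\,g^{-1}(\lambda)$. Two such rays, whether or not they come from the same field, share their point of depth $m\le2b$ exactly when their uniformizers agree modulo $\pD^{\lceil m\rceil+1}$. We extend this rule $G$-equivariantly.

\paragraph{Twigs, for $p=2$.} Let $k\ge1$ be odd. At each point of a ramified ray of depth
\[
m^*=\max(k/2,\;k-2b)
\]
attach one \emph{twig} if $k<4b$, and two if $k>4b$. A twig is a finite tree all of whose ends, the \emph{tips}, have depth
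\[
\max(2k/3,\;k-b).
\]
It is a segment, unless $b=2$ and $k\ge5$. In that case it forks once, at depth $\max(3,k-3)$, into four segments (eight if $k=7$). Length on a twig is a quarter of depth. If the twig is attached at $y_{m^*}$, its points of depth $m$ have stabilizer $S_{\lceil m\rceil}$ in $S$.

\medskip
The \emph{vertices} of $\cT$ are the vertices and midpoints of $\cB$, the other points of integral depth, and the attaching points and tips of twigs.

\subsection{The stable model}

\begin{theo}\label{tower}
The space $Y$ is a tree. It contains $\cT$ as a $G$-stable subtree with the stabilizers prescribed above, and $\varpi$ maps each edge of $\cT$ isometrically into $\PP^1$. Up to the action of $G$, the points $y$ whose residue curve has positive genus are the following, where $S_y^+$ is the kernel of the action of the stabilizer $S_y$ on $C_y$.
\begin{center}\upshape
\begin{tabular}{|c|l|l|l|c|}
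\hline
&$y$&$C_y$&$S_y^+$&$j$\\ \hline\hline
1&$o$&$x_1^px_2-x_1x_2^p=1$&$\Gamma(p)$&$0$\\
2&$y_m$, $L$ unramified, $m=1,2,\dots$&$z^p-z=w^{p+1}$&$S_{m+1}$&$m$\\
3&$y_m$, $L$ ramified, $p$ and $m$ odd&$z^p-z=w^2$&$S_{m+1}$&$(m+1)/2$\\
4&tip, $k=3$&$z^2+z=w^5+bw^3$&$S_4$&$2$\\
5&tip, $k=1$, or $b=1$ and $k\ge5$&$z^2+z=w^3$&$S_{k+1}$&$(k+1)/2$\\
6&tip, $b=2$ and $k\ge5$&$z^2+z=w^3$&$S'$ or $S''$&$(k+1)/2$\\ \hline
\end{tabular}
\end{center}
Here $S'$ and $S''$ are the two subgroups of index $2$ of $S_{k-1}$ which contain $S_{k+1}$ and differ from $S_k$. Each occurs at half of the tips of a twig.

In line $1$ the action is the linear action of $\SL_2(\F_p)$. In the other lines $S_y$ fixes the point at infinity. In lines $2$ to $4$, an element $g\in S_y$ acts on $w$ by a translation, which is non-zero exactly when $v_L(g(1)-1)$ is half the depth of $y$. In every line $\tau(p^j)$ fixes $y$, and the quotient of $C_y$ by it is rational.
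\end{theo}

This is proved in Sections~\ref{tube} and~\ref{two}. Let $\cT_n\subset\cT$ consist of the points of depth at most $2n$ whose foot is at most $n$ edges of $\cB$ away from $o$. The vertices of $\cB$ which are exactly $n$ edges away correspond to the lines $\ell\in\PP^1(\Z/p^n\Z)$.

\begin{theo}\label{main}
Let $p$ be any prime, $n\ge1$ and $\Gamma(p^n)\subseteq H\subseteq\SL_2(\Z_p)$. Then $X_H$ has a semistable model whose special fibre is as follows.
\begin{enumerate}
\item There is one vertical part $\Mb(\cP,\Ig(p^n))/H_\ell$ for each $H$-orbit of lines $\ell$. Above each supersingular point of $\Mb(\cP)$ lie horizontal components whose dual graph is the finite tree $H\backslash\cT_n$. The component of the vertex $\ell$ meets the vertical part of $\ell$ in one point, and there are no further intersections.
\item The component of a vertex $y$ is $C_y/H_y$. In lines $2$ to $6$ this is $C_y$ if $H_y\subseteq S_y^+$ and a projective line otherwise, except when $H_y$ acts through a group of order $p$ which moves $w$ in line $2$ or line $4$. The quotient is then $z^p-z=w^2$ (and $p$ is odd), respectively $z^2+z=w^3$.
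\item The node of an edge $e$ has width $\mathrm{length}(e)/[S_e:H_e]$. The node on the vertical part of $\ell$ has width $1/\bigl((p+1)[S_e:H_e]\bigr)$, where $e$ is the last edge on the path from $o$ to $\ell$.
\end{enumerate}
\end{theo}

\begin{proof}
An element $h$ of the compact group $H$ fixes $o$, and cannot shift an arc issued from $o$ strictly into itself. So $h$ fixes $[o,y]\cap[o,hy]$ pointwise, and the arc $[y,hy]$ is folded in two in $Y/H$. A loop in $Y/H$ would lift to such an arc, hence $Y/H$ is a tree.

The residue curve at the image of $y$ is $C_y/H_y$. We claim that it is rational if $y\notin\cT_n$. It is enough to consider $H=\Gamma(p^n)$ and a translate $y$ of a point of the table. Using $\SL_2(\Z_p)$, place the foot of $y$ on a half-line leaving $o$ away from the end fixed by the $\tau(c)$. As $\GL_2(\Q_p)$ is the product of the upper triangular group and $L^\times$, the point $y$ is then obtained from a point of the table by an upper triangular element. That element conjugates $\tau(p^j\Z_p)$ to $\tau(p^{i+j}\Z_p)$, where $i$ is the number of whole edges of $\cB$ between $o$ and the foot. Since $y\notin\cT_n$ we have $i+j\ge n$, which proves the claim.

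The ends of $Y/\Gamma(p^n)$ correspond to the branches of the Katz--Mazur fibre at the supersingular point~\cite[\S2]{BL}, compatibly with $n$. Each end of $\cB$ leaves every compact subset of $Y$ (Section~\ref{BT}), so we get an $\SL_2(\Z_p)$-equivariant map from the set $\PP^1(\Z_p)$ of ends of $\cB$ to $\varprojlim\PP^1(\Z/p^n\Z)$. It is the identity, because the stabilizer of a point fixes no other point. Now take the images of $\cT_n\cup\cB$ in all the tubes, and add the generic points of the vertical parts. We obtain a finite graph, connected in each component of $X_H$, which contains all loops and all points of positive genus. By~\cite[\S\S3--4]{BPR} it is the skeleton of a semistable model with the stated vertices, and widths are lengths of edges. This gives~(1).

For~(2), a non-trivial group of automorphisms of an elliptic curve which fixes a point has rational quotient. This settles lines 5 and 6. In lines 2 to 4 the quotient is rational if some element acts non-trivially and fixes $w$. Otherwise $H_y$ acts through a group of $p^i$ translations, and the quotient is an Artin--Schreier cover of a line. By the Hurwitz formula its conductor $c'$ and the conductor $c$ of $C_y$ satisfy $c-1=p^i(c'-1)$. For $i>0$ this leaves $(c,c')=(p+1,2)$ with $p$ odd in line 2. In line 4, where $S_y$ induces only two translations, it leaves $(c,c')=(5,3)$.

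Since $\varpi$ is an $S$-torsor, the morphism $Y/H\to\PP^1$ has local degree $[S_y:H_y]$ at the image of $y$. This degree is constant on an open edge, and a morphism of curves multiplies lengths by the local degree~\cite[\S3.5]{CTT}. That is the first formula of~(3). Beyond the vertex $\ell$, the index is multiplied by $p$ at each edge of $\cB$. Summing the geometric series gives the second formula.
\end{proof}

\begin{rema}\label{stable}
The stable model is obtained by contracting, one after the other, the rational components with fewer than three nodes; widths add along a contracted chain. Any coarse modular curve is the quotient of some $X_H$ by a finite group, which acts on the tubes through $G$. The quotient of our model is semistable, and the width of a node is multiplied by the order of its stabilizer, the group being taken to act faithfully~\cite[10.3.48]{Liu}.
\end{rema}

\begin{rema}
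For $H=\Gamma(p)$ the path from $o$ to a vertical part has total width $1/(p^2-1)$, as in~\cite{EP}. For $\Gamma_0(p^4)$, the components of lines 2 and 3 are attached by nodes of widths $1/(p^2(p+1))$ and $1/(4p^3)$, as in~\cite{Ts}.
\end{rema}

\section{The supersingular tube in infinite level}
\label{tube}

\subsection{The equation of $Y$}

Let $\V$ and $\V'$ be the universal covers of the formal groups with logarithms $\sum T^{p^{2i}}/p^i$ and $\sum T^{p^i}/(-p)^i$. We identify perfectoid spaces with their tilts, which changes neither topological spaces nor residue curves. Both $\V$ and $\V'$ are then the perfect open unit disc over $C^\flat$. We write $+$ for their group laws, which agree with ordinary addition up to multiples of the product of the summands. Put $\nu=(p^2-1)v$ on $C^\flat$. The group $\V$ is a $D$-vector space, and the leading term of $dx$ is $\gamma x^{p^{v_D(d)}}$, where $\gamma\in\F_{p^2}^\times$ is the leading coefficient of $d$.

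We use the following known facts. The first two are in~\cite[\S2]{We} and~\cite[\S\S6.3--6.4]{SW}, with explicit formulas in~\cite[Part~1]{BW}. The third is Lubin--Tate theory, cf.~\cite{Gr}.
\begin{itemize}
\item[(Y1)] For some $t\in\V'(C)$, which we may scale so that $\nu(t)=p+1$,
\[
Y=\{(x_1,x_2)\in\V^2:\delta(x_1,x_2)=t\},\qquad
\delta(x,y)=\sum_{a\in\Z}(-1)^ax^{p^a}y^{p^{1-a}}\in\V'.
\]
The map $\delta$ is $\Q_p$-bilinear and alternating, and $\delta(dx,y)=\delta(x,\bar dy)$. If a point is viewed as a linear map $A\colon\Q_p^2\to\V$, then $(g,d)$ sends it to $d\circ A\circ g^{-1}$.
\item[(Y2)] The quasi-logarithms $\theta_\epsilon(x)=\sum_{i\equiv\epsilon\,(2)}p^{i/2}(x^{p^{-i}})^\sharp$, for $\epsilon=0,1$, are additive. They are respectively linear and antilinear over $\Q_{p^2}$. On $Y$ the matrix $(\theta_\epsilon(x_i))$ has rank one, and $\varpi=\theta_0(x_1)/\theta_1(x_1)$.
\item[(Y3)] The points $(x,dx)\in Y(C)$, with $d\in D$, are the points with complex multiplication (CM) by $\Q_p(d)$. Those with a given field form one $G$-orbit.
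\end{itemize}

Put $\mu(r,s)=\min_a(p^ar+p^{1-a}s)$. The series $\delta(x,y)$ has a single dominant term, of valuation $\mu(\nu(x),\nu(y))$, unless $\nu(y)=p^{2j}\nu(x)$ for some integer $j$. In that case it has two, with sum
\begin{equation}\label{binomial}
\pm x^{c_j}(\zeta^p-\zeta),\qquad \zeta=y^{p^{-j}}/x^{p^j},\qquad c_j=p^j(p+1).
\end{equation}

\subsection{The quotient by the unipotent subgroup}

\begin{lem}\label{torsor}
The map $\kappa\colon Y\to\V\setminus\{0\}$, $(x_1,x_2)\mapsto x_1$, is a pro-\'etale torsor under $\Q_p$, acting through $\tau$. For $x\ne0$, the map $\delta(x,\cdot)$ sends $\{\nu\ge s\}$ onto $\{\nu\ge\mu(\nu(x),s)\}$ on geometric points.
\end{lem}

\begin{proof}
On the Fargues--Fontaine curve, $\V$ and $\V'$ are the spaces of sections of $\cO(1/2)$ and $\cO(1)$, and $\delta$ is the exterior product. As $\cO(1/2)$ is stable, a non-zero section gives an exact sequence $0\to\cO\to\cO(1/2)\to\cO(1)\to0$. Now $H^0(\cO)=\Q_p$, and $H^1(\cO)$ vanishes pro-\'etale locally (see~\cite[\S\S II.2--II.3]{FS}, where this sequence is also used). This gives the first assertion and the surjectivity of $\delta(x,\cdot)$. Among the preimages $y$ of a given element, choose one of maximal valuation. If the two terms~(\ref{binomial}) cancelled, $y$ would have the leading term of an element of $\Q_px$, against maximality. Hence $\nu(\delta(x,y))=\mu(\nu(x),\nu(y))$.
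\end{proof}

Let $\psi_j$ be the \'etale torsor $Y/\tau(p^{j+1}\Z_p)$. Over a closed disc or a circle it is induced from a finite cyclic cover, which descends to the usual, non-perfect, disc or circle. Let $w$ be a coordinate of norm one. Artin--Schreier--Witt theory gives an equation
\begin{equation}\label{ASW}
\mathrm{Frob}(\mathbf z)-\mathbf z=(a_l,\dots,a_1,a_0),
\end{equation}
where the $a_i$ are (Laurent) polynomials in $w$ whose monomials have exponent prime to $p$ and norm at least one. Looking at the first non-zero component, respectively the first non-integral one, we see that:
\begin{itemize}
\item[(D1)] the decomposition group at the Gauss point is the whole monodromy group;
\item[(D2)] the cover is unramified at the Gauss point if and only if all the $a_i$ are integral, and it is then trivial on every residue disc.
\end{itemize}
The residue curve of a point of $Y$ above the Gauss point is the Galois cover of the $w$-line whose group is the decomposition group modulo inertia.

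\subsection{Horizontal components}

Let $A=(x,x_2)\in Y(C)$. \emph{In all computations around such a point we divide $\nu$ by $\nu(x)$.} For $r>1$ let $\Delta_r=\{x+w:\nu(w)\ge r\}$, so that discs shrink as $r$ grows. Write $x_2=dx+u$ with $d\in D$, and define coordinates $w,w'$ at $A$ by writing a point of $\V^2$ as $(x+w,\;x_2+\bar dw+w')$. By the identities in~(Y1), the equation of $Y$ becomes
\begin{equation}\label{master}
\delta(x+w,w')=F(w),\qquad F(w)=\delta(w,dw)+\delta(u,w).
\end{equation}

We can choose $d$ with $\nu(u)$ maximal, since $D$ is locally compact. The upper triangular elements of $G$ are compatible with $\kappa$. Using them to translate $d$ by $\Q_p$ and to scale it, we reach one of two \emph{normalized} cases:
\begin{itemize}
\item $d=0$, and we put $\rho=1$;
\item $d=\alpha$ is reduced and $\rho:=\nu(\alpha^{-1}u)>1$.
\end{itemize}
In the second case $\delta(x,\alpha x)$ and $t$ have the same leading term. So the first case holds on all but finitely many residue discs of any circle.

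Let $f(r)$ be the valuation of $F$ on $\Delta_r$, and define $R_j$ by $f(R_j)=c_j$. Put
\[
Z(A,r)=\{\nu(w)\ge r,\ \mu(1,\nu(w'))\ge f(r)\}\subset Y.
\]
By Lemma~\ref{torsor} this is a torsor over $\Delta_r$ under $p^j\Z_p$, where $R_{j-1}<r\le R_j$. For $r=R_j$, formula~(\ref{binomial}) and Hensel's lemma show that its first layer has reduction
\[
E_j\colon\quad\zeta^p-\zeta=\pm F(w)/x^{c_j}.
\]
We call an index $j$ with $R_j>1$ \emph{regular} if this Artin--Schreier cover is connected.

\begin{propo}\label{local}
Let $A$ be normalized and $R_j>1$.
\begin{enumerate}
\item If $R_j>\rho$, then $j$ is regular and $E_j$ is rational.
\item If $R_j\le\rho$ and $b=0$, then $j$ is regular.
\item If $R_j\le\rho$ and $b>0$, then $j$ is regular and $E_j$ is rational, except when $R_j=\rho$ and the residue of $u/x^{2\rho}$ takes one particular non-zero value.
\item Suppose that $j$ is regular. At the Gauss point of any disc or circle strictly containing $\Delta_{R_j}$, the inertia group contains $p^j\Z_p$. The residue curves above $\Delta_r$ are radicial over the $w$-line for $R_{j-1}<r<R_j$. If $j+1$ is regular too, those above $\Delta_{R_j}$ are $E_j$.
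\end{enumerate}
\end{propo}

\begin{proof}
(1) The summand $\delta(u,w)$ of $F$ dominates. If its leading term is a monomial $w^{p^i}$, we are done. Otherwise, by~(\ref{binomial}), the right-hand side of $E_j$ is $e(\zeta'^p-\zeta')$, where $\zeta'$ is a coordinate on the perfect line, $e=\pm\gamma^{p+1}$, and $\gamma$ is the residue of some $u^{p^i}/x^{p^j}$. This is equivalent to $(e^{1/p}-e)\zeta'$. If $e\in\F_p$, then $\gamma\in\F_{p^2}$, so $u$ has the leading term of an element of $Dx$. That contradicts the choice of $d$.

(2) The leading term of $F$ is an additive polynomial plus a non-zero multiple of $w^{p+1}$ if $\alpha$ is a unit, and of $w^{2p}$, with $p$ odd, if $\alpha$ is a uniformizer.

(3) After scaling $w$ the right-hand side is $\gamma w^4+\gamma'w^2$, where $\gamma$ is the leading coefficient of $\alpha$ and $\gamma'$ is the residue of $u/x^{2R_j}$. It is equivalent to $(\gamma+\gamma'^2)w^4$.

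(4) The torsor $\psi_j$ is non-trivial on $\Delta_{R_j}$, so by~(D2) it is ramified at the Gauss points in question. The rest follows, because the decomposition group is contained in the structure group of $Z(A,r)$.
\end{proof}

\subsection{The Bruhat--Tits tree}
\label{BT}

Consider the circle on which the undivided valuation of $x_1$ is $\nu_1$, and let $j$ be least with $p^j\nu_1\ge1$. By Lemma~\ref{torsor} the monodromy of $\kappa$ on it lies in $p^j\Z_p$. At a point with $d=0$ we have $R_i>1$ if and only if $p^i\nu_1>1$, and then Proposition~\ref{local} puts $p^i$ in the inertia group. So if $p^j\nu_1>1$, the decomposition and inertia groups are both $p^j\Z_p$. If $\nu_1=1$, the first layer reduces to the Drinfeld curve $x_1x_2^p-x_1^px_2=1$, and inertia is $p\Z_p$. The circles $\nu_1=p^{-j}$ are translates of that one.

Together with~(D1), this shows that decomposition groups increase along every path towards the puncture of $\V\setminus\{0\}$, and exhaust $\Q_p$. Such a path therefore has a unique lift with given origin, and any two lifted paths merge. The set $Z_y$ of points whose lifted path passes through $y$ has no boundary point other than $y$. Hence $Y$ is a tree. If $y$ lies above the Gauss point of $\Delta_r$, then $Z_y$ is a connected component of $\kappa^{-1}(\Delta_r)$.

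Let $\cB$ be the preimage of the set of Gauss points of circles. Its vertices above $\nu_1=p^{-j}$ are indexed by $\Q_p/p^j\Z_p$, so it is the Bruhat--Tits tree with its action of the upper triangular group. The vertex $o$ is the only point with $\nu(x_1)=\nu(x_2)=1$ that reduces to the generic point of the Drinfeld curve. It is thus fixed by $G\cap(\GL_2(\Z_p)\times\cO_D^\times)$, which acts linearly on that curve. By the Iwasawa decomposition, $\cB$ is $G$-stable and carries the usual action. Along the end fixed by the $\tau(c)$, the valuation $\nu(x_1)$ tends to infinity, so all ends leave every compact set.

On the edge $1/p<\nu_1<1$, the dominant terms of $\theta_0$ and $\theta_1$ are those with $i=-2$ and $i=-1$. So $\varpi$ has a non-constant monomial as leading term, and $v(\varpi)=-\frac12+\frac{p\nu_1}{p+1}$. The edge maps injectively onto a segment of length $(p-1)/(p+1)$, and its midpoint is $\nu_1=(p+1)/2p$.

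\subsection{Rays and their lengths}
\label{rays}

A series on a closed disc whose leading term is non-constant is not a unit, so it has a zero. Applied to $\delta(x,\alpha x)-t$, this gives a CM point $A_0=(x,\alpha x)$ for every reduced $\alpha$. The undivided valuation of $x$ is $1$ if $L$ is unramified and $(p+1)/2p$ otherwise. For integers $m\ge0$ put
\[
r_m=\begin{cases}p^m&L\text{ unramified},\\ \frac12\bigl(p^{\lfloor m/2\rfloor}+p^{\lceil m/2\rceil}\bigr)&L\text{ ramified},\end{cases}
\qquad s_m=q^m.
\]
Interpolate both linearly, and put $\rho_m=\min(s_m,p^br_m)$. The minimum is $s_m$ for $m\le2b$ and $p^br_m$ for $m\ge2b$.

At $A_0$ we have $f(r)=(p+1)r$ and $R_j=r_j$ if $L$ is unramified, and $f(r)=2pr$ and $R_j=r_{2j-1}$ otherwise. Hence
\begin{equation}\label{box}
Z(A_0,r_m)=\{\nu(w)\ge r_m,\ \nu(\alpha^{-1}w')\ge s_m\}.
\end{equation}
The same formulas hold at any point $(x,\alpha x+u)$, in the range $r\le\nu(\alpha^{-1}u)$. All indices are regular at $A_0$. So the set~(\ref{box}) is $Z_{y_m}$ for a unique point $y_m$, and the $y_m$ form the arc from $\cB$ to $A_0$. Proposition~\ref{local} gives the curves of lines 2 and 3, and shows that the other $y_m$ with $m>0$ have genus zero.

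\begin{lem}\label{CM}
Let $m>0$ and $A=(x',\alpha x'+u)\in Y(C)$.
\begin{enumerate}
\item In the coordinates at $A_0$ one has $u=w'-\eta w$. So $A\in Z_{y_m}$ implies $\nu(\alpha^{-1}u)\ge\rho_m$.
\item If $\nu(\alpha^{-1}u)\ge\rho_m$, there is a CM point $(x'',\alpha x'')$ with $\nu(x''-x')\ge r_m$.
\item Suppose that $A=(x',\alpha'x')$ is CM. If $m\le2b$, then $A\in Z_{y_m}$ if and only if $\alpha'\equiv\alpha$ modulo $\pD^{\lceil m\rceil+1}$. If $m>2b$ and $A\in Z_{y_m}$, then $\Q_p(\alpha')\simeq L$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate. For~(2) we must solve $\delta(x',\eta w)+\delta(w,\alpha w)=\delta(x',u)$ with $\nu(w)\ge r_m$. The leading terms of the two series on the left do not cancel, and by the definition of $\rho_m$ the valuation of their sum is at most that of the constant on the right. So there is a solution.

In~(3), the congruence is necessary by~(1). Conversely, suppose that it holds and that $\nu(w)=r_l$ with $0\le l<m\le 2b$. Then $w'=u+\eta w$ satisfies $\nu(\alpha^{-1}w')>s_l$, so the two sides of~(\ref{master}) have different valuations. Hence $\nu(w)\ge r_m$, and then $\nu(\alpha^{-1}w')\ge s_m$. Finally let $m>2b$. Then (1) gives $v_D(\alpha'-\alpha)>2b+v_D(\alpha)$, which suffices if $\alpha$ is a unit. If $\alpha$ is a uniformizer, the minimal polynomial of $\alpha'$ takes at $\alpha$ a value with $v_L\ge2b+3>2v_L(\eta)$, and Hensel's lemma applies.
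\end{proof}

By Proposition~\ref{local} and part~(2), a point of positive genus outside $\cB$ lies on the arc towards a CM point, unless the exception in Proposition~\ref{local}(3) occurs.

We now compute lengths. On $\Delta_r$, the map $\varpi$ is given by
\[
\varpi(x+w)-\varpi(x)=\frac{\theta_1(x)\theta_0(w)-\theta_0(x)\theta_1(w)}{\theta_1(x)\theta_1(x+w)}.
\]
On both circles under consideration $\theta_1$ has a single dominant term, so the denominator has constant absolute value. The Gauss point of $\Delta_r$ therefore maps to that of a disc around $\varpi(x)$, whose radius is proportional to the norm of the numerator.

If $L=\Q_{p^2}$, the rank condition in~(Y2) forces $\theta_0(x)=0$. For $p^{2i}\le r\le p^{2i+2}$ we have $v(\theta_0(w))=i+p^{-2i}r/(p^2-1)$, which gives the first two cases of~(\ref{lengths}).

At \emph{every} point $x$ of the circle $\nu_1=(p+1)/2p$ we have $v(\theta_0(x))=v(\theta_1(x))$. The series $\theta_0(w)$ and $\theta_1(w)$ have no monomial in common. For $p^i\le r\le p^{i+1}$ the smaller of their valuations is $\frac{i-1}2+\frac{p^{-i}r}{2(p-1)}$. So the points above $\Delta_{r_m}$ are at distance $m/4$ from $\cB$. This gives the last case of~(\ref{lengths}), and it will apply to twigs as well.

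\subsection{The action of $G$}
\label{action}

Let $y$ be one of the points whose distance to $\cB$ was just computed, and $A\in Z_y$. For $\gamma\in G$,
\begin{equation}\label{stab}
\gamma y=y\iff\gamma A\in Z_y.
\end{equation}
Indeed, if $\gamma A\in Z_y$, then $y$ and $\gamma y$ lie on the arc from $\gamma A$ to $\cB$, at the same distance from $\cB$. The point $(g,d)A_0$ has coordinates $w=\xi(1)x$ and $w'=(\xi(\alpha)-\bar\alpha\xi(1))x$. By~(\ref{box}), the stabilizer of $y_m$ is $G_m$ for integral $m$.

The upper triangular elements of $G$ are transitive on the CM points with field $L$, so these points form $\kappa^{-1}(D^\times x)$. Their arcs separate only where $r$ is a power of $p$ or one of the $R_j$, hence only at integral depth. With Lemma~\ref{CM}(3), this identifies the union of $\cB$ and of the arcs to CM points with the tree of Section~\ref{tree}, twigs excepted. It also shows that for unramified $L$ the vertex $o$ has $p^3-p$ successors on rays, and each $y_m$ with $m=1,2,\dots$ has $p^3$.

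\begin{lem}\label{move}
Let $A=(x,\alpha x+u)\in Y(C)$ with $\nu(\alpha^{-1}u)\ge\rho>1$, and let $g=1+\xi\in S_l$. The coordinates $w$ and $\alpha^{-1}w'$ of $A\circ g$ at $A$ are $\xi(1)x$ and $\alpha^{-1}(\xi(\alpha)-\bar\alpha\xi(1))x$, up to terms of valuation at least $q^{\lceil l/2\rceil}\rho$. If $R_j=r_m\le\rho$ and $g\in S_{m+1}$, then $A$ and $A\circ g$ lie on one section of $\psi_j$ over a disc $\Delta_r$ with $r>R_j$.
\end{lem}

\begin{proof}
We have $A(\lambda)=\lambda x+\partial(\lambda)u$, where $\partial(\lambda)\in\Q_p$ is the coefficient of $\alpha$ in $\lambda$. Moreover $v_L(\alpha\partial(\lambda))\ge v_L(\lambda)$, and by~(\ref{Gm}) both $\xi(1)$ and $\xi(\alpha)/\alpha$ have $v_L\ge\lceil l/2\rceil$. This gives the first assertion. For $l=m+1$ we get $\nu(w)>r_m$ and $\nu(\alpha^{-1}w')>s_m$. So $A\circ g\in Z(A,r)$ for some $r>R_j$, and that set is a torsor under a subgroup of $p^{j+1}\Z_p$.
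\end{proof}

Thus $S_m$ acts on the $w$-line at $y_m$ by translation by the leading term of $\xi(1)x$, which is visible exactly when $v_L(\xi(1))=m/2$. For even $m$ all $q$ such translations occur: choose $g\in S$ with the required first column, and correct it by some $\tau(c)$. The subgroup $S_{m+1}$ acts trivially on $C_{y_m}$ by the lemma. It is the whole kernel, since an element of the kernel fixes the direction of $y_{m+1}$. In particular $[S_m:S_{m+1}]=p$ for ramified $L$. This proves Theorem~\ref{tower} for odd $p$.

\section{The prime $2$}
\label{two}

Let $p=2$ and let $\alpha$ be a uniformizer. Fix $j\ge1$ and put $k=2j-1$, so that $r_k=3\cdot2^{(k-3)/2}$. It remains to study the points at which $j$ is not regular.

\subsection{Swan conductors}

For a torsor on a disc, given by~(\ref{ASW}), put $\sw=\max(0,\max_i-2^i\nu(a_i))$. If $\sw>0$, the leading term of $\sum a_i^{2^i-1}da_i$ is a non-zero form $P(w)\,dw$ over $\Fb_2$. These are Kato's Swan conductor and refined Swan conductor. The number $\sw$ and the divisor of $P$ are independent of the equation and of the coordinate (\cite{Ka}, \cite[\S3]{Ma}). Restricting~(\ref{ASW}) to concentric discs gives the first two of the following properties.
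\begin{itemize}
\item[(S1)] As $r$ increases, $\sw$ decreases at rate $1+\deg P$ on arriving at a disc, and at rate $1+\operatorname{ord}_aP$ on leaving it through the residue class $a$. So a packet of zeros can be followed, possibly splitting, until $\sw$ vanishes. If it has $Z$ zeros at that moment, the residual cover has Swan conductor $1+Z$ at infinity.
\item[(S2)] One has $\sw(\psi_j)\ge2\,\sw(\psi_{j-1})$. If the inequality is strict, $P$ is a square.
\item[(S3)] If $r=2^i$ with $i\ge1$, the divisor of $P$ is invariant under a group of four translations.
\end{itemize}
For (S3), an element $d\in1+\pD^i$ preserves $\Delta_r$, and these elements induce all translations by $\F_4$ in a suitable coordinate. Lifting $d$ to $(\operatorname{diag}(1,\Nrd d),d)\in G$ shows that it multiplies the class of $\psi_j$ by a unit. From now on $\sw$ and $P$ refer to $\psi_j$.

\subsection{The exceptional discs}

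If $j$ is not regular at $A$, then $\rho=r_k$. The equation $\rho_m=r_k$ has the solution $m=m^*$. By Lemma~\ref{CM}(2), the point $\kappa(A)$ lies in the disc $\Delta_{r^*}$ around a CM point $A_0$, where $r^*=r_{m^*}$.

On $Z_{y_{m^*}}$, the dominant summand of $u=w'-\eta w$ is $w'$ if $k<4b$, and $\eta w$ if $k>4b$. In both cases its leading term is a monomial $w^{2^i}$ (in the first case by~(\ref{master}), as $m^*$ is not an integer). So Proposition~\ref{local}(3) singles out one residue disc of $\Delta_{r^*}$, which we call \emph{exceptional}. Above it there is one direction at $y_{m^*}$ if $k<4b$, and there are two if $k>4b$, since $m^*$ is then an odd integer.

At points of the exceptional disc $\nu(u)$ is maximal, because $r_k$ is not a power of $2$. So the disc contains no CM point, all indices other than $j$ are regular on it, and
\begin{equation}\label{swprev}
\sw(\psi_{j-1})=\max(0,\;r_k/2-r)
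\end{equation}
there. By Proposition~\ref{local}, the new points of positive genus are those above the discs where a non-empty packet of zeros of $P$ reaches $\sw=0$.

To count zeros, let $m$ be slightly smaller than $m^*$. A point of $Z_{y_m}$ in a general direction has $\rho=\rho_m$. Its $R_j$ solves $2\rho_m+2R_j=4r_k$, and $j$ is regular. In that direction $\sw$ decreases at rate $1$ and vanishes at $R_j$. Hence $\sw=2r_k-\rho_m-r_m$ on $\Delta_{r_m}$. On $\Delta_{r^*}$ we thus have $\sw=r_k-r^*$, and $\deg P$ is the left derivative of $\rho_m$ with respect to $r_m$:
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
&$k=1$&$k=3$&$b=1,\ k\ge5$&$b=2,\ k=5$&$b=2,\ k=7$&$b=2,\ k\ge9$\\ \hline\hline
$r^*$&$5/4$&$7/4$&$r_k/2$&$5/2$&$7/2$&$r_k/4$\\
$\sw$&$1/4$&$5/4$&$r_k/2$&$7/2$&$17/2$&$3r_k/4$\\
$\deg P$&$2$&$4$&$2$&$4$&$8$&$4$\\ \hline
\end{tabular}
\end{center}
In every other direction $\sw$ vanishes at $r_k$, so all these zeros lie in the exceptional direction.

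Let $y$ be a point of depth $m<k$ in one of the exceptional directions at $y_{m^*}$, above a disc on which $\psi_j$ is non-trivial. Then $Z_y=Z(A,r_m)$ for any classical $A\in Z_y$. We claim that
\begin{equation}\label{twigstab}
S_y=S_{\lceil m\rceil}\qquad\text{if }m\le\max(1,k-1).
\end{equation}
By induction on the depth, both groups lie in $S_l$, where $l=\max(1,\lceil m\rceil-1)$. The error terms of Lemma~\ref{move} then have valuation at least $2^{\lceil l/2\rceil}r_k\ge s_m$, and (\ref{stab}) gives the claim. By the same lemma, $S_{k+1}$ acts trivially on $C_y$.

\begin{lem}\label{h}
Let $b=2$ and $k\ge5$. Let $y$ be as above, over a disc $\Delta_r$ with $r>r_{k-4}$, $\sw>0$ and $r+\sw=r_{k-1}$. For $g\in S_{k-1}\setminus S_k$ there are a constant $c\neq0$ and a function $h$ on $C_y$, regular away from infinity, such that $h^2+h=cP$. If a packet of zeros leaves $y$ in the direction $Q$ and ends at $y'$, then $g$ acts trivially on $C_{y'}$ if $h(Q)=0$, and as $\tau(2^j)$ if $h(Q)=1$.
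\end{lem}

\begin{proof}
On $Z_y$ the torsor $\psi_j$ has an equation~(\ref{ASW}) with right-hand side $\mathbf a=(a_1,a_0)$. By Lemma~\ref{move}, $g$ changes the coordinate $w$ of norm one into $w+\epsilon$, where $\epsilon$ has a constant leading term, of valuation $r_{k-1}-r=\sw$. Put $\mathbf h=g^*\mathbf z-\mathbf z$ and $e_i=a_i(w+\epsilon)-a_i(w)$. Then
\[
\mathrm{Frob}(\mathbf h)-\mathbf h=\mathbf a(w+\epsilon)-\mathbf a(w)=(e_1,\;e_0+a_1e_1).
\]
This vector is integral and reduces to $(0,cP)$. So $\mathbf h$ is integral. Its reduction has the form $(0,h)$, by the last assertion of Lemma~\ref{move} applied to $\psi_{j-1}$.

Another choice of centre and equation adds to $\mathbf z$ a vector $(b_1,b_0)$ of functions of $w$ with $2^i\nu(b_i)\ge-\sw/2$. By the same computation this does not change $h$. So we may take the centre in the disc below $y'$. Then $\mathbf z$ and the rescaled $w$ reduce to coordinates on $C_{y'}$. The element $g$ fixes the latter, since $y'$ has depth less than $k-1$, and adds $(0,h(Q))$ to the former.
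\end{proof}

The function $h$ is a polynomial in $w$ if $C_y$ is radicial over the $w$-line, and also if $g$ commutes with all the $\tau(c)$.

\subsection{The twigs}

\paragraph{The cases $k=1$, and $b=1$ with $k\ge5$.} Here $\psi_{j-1}$ is trivial on the exceptional disc. By~(S2) the two zeros never separate. So $\sw$ decreases at rate $3$, and vanishes at $r=4/3=r_{2/3}$, respectively at $r=2r_k/3=r_{k-1}$. The residue curve is a double cover of conductor $3$, that is, $z^2+z=w^3$. The group $S_k/S_{k+1}$ is generated by the covering involution $\tau(2^j)$. For $k\ge5$ the elements of $S_{k-1}\setminus S_k$ move $w$. So the kernel is $S_{k+1}$.

\paragraph{The case $k=3$.} Again $\psi_{j-1}$ is trivial. If the four zeros separated before $r=2$, we would have $\sw>0$ and $\deg P=2$ at $r=2$, against~(S3). So $\sw$ decreases at rate $5$ and vanishes at $r=2=r_2$. As before, the kernel is $S_4$.

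The residue curve is $z^2+z=aw^5+cw^3+c'w$, and as in~(S3) its class is invariant under translation by $\F_4$. This means that $(a+a^4)\epsilon+(c^2+c^4)\epsilon^2=0$ for all $\epsilon\in\F_4$, so $a\in\F_4^\times$ and $c\in\F_2$. After scaling $w$ by $\F_4^\times$ and translating it, the curve is $z^2+z=w^5+cw^3$. Translation by $\epsilon$ lifts to $z\mapsto z+\epsilon^2w^2+(\epsilon+c\epsilon^2)w+\text{constant}$. The commutator of the lifts of two independent translations is therefore $z\mapsto z+c$.

Two generators of a quaternion group of order $8$ in $D^\times$, corrected by elements $\tau(\cdot)$ so as to fix the tip, provide such lifts. Their commutator is $-1\in D^\times$, which acts as $-1\in S$. By~(\ref{Gm}), $-1$ lies in $S_4$ if and only if $b=2$. Hence $c\equiv b$ modulo $2$.

\paragraph{The case $b=2$, $k=5$.} Along any packet, $\sw\ge16-5r$. By~(\ref{swprev}) the inequality in~(S2) is strict as long as $\sw>0$, so each packet has two or four zeros. Hence $r+\sw$, which equals $6$ at $r=5/2$, reaches $4=r_4$ at some $r\in[3,7/2]$. Apply Lemma~\ref{h} there to $g=-1\in S_4\setminus S_5$. We get $cP=h^2+h$ for a polynomial $h$. As $P$ is a square, so is $h$. Therefore $\deg P=4$, no separation has occurred, $r=3$, and $P$ has two distinct double zeros.

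At $r=3=r_3$ the residue curve is the double cover $E_{j-1}$, so the twig forks into four segments. On each of them $\sw$ decreases from $1$ at rate $3$, and vanishes at $r=10/3=r_{10/3}$. The residue curve there is $z^2+z=w^3$.

\paragraph{The case $b=2$, $k\ge7$.} Put $r^\circ=r_{k-3}=r_k/3$, a power of $2$. If the zeros stay together until $r^\circ$, the table gives $\sw=r^\circ=2\,\sw(\psi_{j-1})$ there. If they separated earlier, $\sw$ would be larger. Then (S2) and~(S3) would make $\deg P$ a multiple of $8$, although $0<\deg P<8$. So they stay together.

On $\Delta_{r^\circ}$ the zeros are simple, since a multiple zero would violate the inequality in~(S2) just beyond. The residue curve is radicial there, so the twig forks into $\deg P$ segments. On each of them $\sw$ decreases at rate $2$, and vanishes at $3r^\circ/2=r_{k-2}$. The residual cover is cyclic of degree $4$, with conductors $1$ and $2$. It has genus one and an automorphism of order $4$ with a fixed point, so it is isomorphic to $z^2+z=w^3$.

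\paragraph{Kernels in the last two cases.} For $k=5$ the stabilizer of a tip is $S_{k-1}$. For $k\ge7$ it is $S_{k-2}$, and Lemma~\ref{move} shows that its subgroup $S_{k-1}$ of index $2$ is the kernel of the action on $E_{j-1}$. In both cases the kernel of the action on the residue curve of a tip lies between $S_{k+1}$ and $S_{k-1}$, and does not contain $\tau(2^j)\in S_k$. Lemma~\ref{h} applies at the fork, with $h$ a polynomial in $w$ (take $g=-1$ if $k=5$). The polynomials $h$ and $h+1$ have the same degree, and all zeros of $P$ have the same multiplicity. So the kernel is generated by $S_{k+1}$ and $g$ at half of the tips, and by $S_{k+1}$ and $g\tau(2^j)$ at the others.

\medskip
Lengths on twigs were computed in Section~\ref{rays}, and stabilizers in~(\ref{twigstab}). The union of $\cB$ and of the arcs to CM points and to points of positive genus is $G$-stable, and we have shown that it is $\cT$. This completes the proof of Theorem~\ref{tower}. \qed

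\begin{rema}
The first twig can be checked by hand. The cover $X_0(24)\to X_0(6)$ has the elliptic quotient $y^2=c(c+1)(9c+1)$. Putting $c+1=\sqrt8\,s/3$ turns it into $y^2=17-3\sqrt8\,(s+1/s)$. That curve has good reduction above a disc $v(s-s_0)\ge1/6$ with $v(s_0-1)=1/8$. These two numbers are a quarter of the depths $2/3$ and $1/2$.
\end{rema}

\section{Non-split Cartan structures}
\label{Cartan}

In this section $p$ is odd and $n\ge1$. The case $n=1$, $p>3$ of the models below is~\cite[\S3]{EP}.

Let $\chi$ be the Lubin--Tate character of the inertia group of $\Q_p$, with values in $\Z_{p^2}^\times$. Let $W$ be the totally ramified extension of $\Z_p^{\mathrm{ur}}$ cut out by $\chi$ modulo $\pm(1+p^n\Z_{p^2})$. Its degree is $p^{2n-2}(p^2-1)/2$.

Let $\cA_n$ be the following tree of curves, in generations $1,\dots,n-1$ (it is empty if $n=1$). Generation $1$ consists of a single curve. A curve of odd generation is $z^p-z=w^{p+1}$ and meets $p^3$ curves of the next generation, if there is one. A curve of even generation is $z^p-z=w^2$ and likewise meets $p$ curves of the next generation.

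\subsection{Stable model for $\Mb(\cP,\Gamma_\ns(p^n))$}

\begin{theo}\label{NS}
The curve $\Mb(\cP,\Gamma_\ns(p^n))$ has a semistable model over $W$ with two vertical parts, both isomorphic to $\Mb(\cP,\Ig(p^n)/\{\pm1\})$. Above each supersingular point they are linked by one curve
\[
U^2=V^{p+1}+1,
\]
through two nodes of thickness $1$. At each of the $p+1$ points $U=0$ a copy of $\cA_n$ is attached by its first curve. The node joining a curve of generation $m$ to its predecessor has thickness
\[
\frac{p-1}2\,p^{\lfloor3m/2\rfloor-1}.
\]
Whenever this model is stable, $W$ is the smallest extension of $\Z_p^{\mathrm{ur}}$ over which stable reduction holds.
\end{theo}

\begin{proof}
Let $\iota\in M_2(\Z_p)$ generate the Cartan algebra, with $\iota^2$ a non-square unit. Let $T$ be the group of elements of norm one of $\Z_p[\iota]$, and $T_l=T\cap\Gamma(p^l)$. We apply Theorem~\ref{main} to $H=T\,\Gamma(p^n)$.

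\emph{The tree $\cB$.} The group $T$ has two orbits on $\PP^1(\Z/p^i\Z)$, with stabilizers $\pm T_i$. This gives the vertical parts, and shows that $H\backslash\cB$ consists of two half-lines. The $i$th edge of each has index $[S_e:H_e]=\frac12(p-1)p^{2n+i-2}$. The widths along a half-line add up to $2/(p^{2n-2}(p^2-1))$. In coordinates which diagonalize $T$, the Drinfeld curve is $x^{p+1}-y^{p+1}=2$. As in~\cite{EP}, the invariants $U=x^{p+1}-1$ and $V=xy$ give the component of $o$.

\emph{Feet other than $o$.} Choose $\alpha$ of trace zero, and let $\beta=g\alpha g^{-1}$ be the matrix attached to the translate of a ray by $(g,d)$. Using the corresponding identification of $\Q_p^2$ with $L$, write matrices as $\lambda\mapsto a\lambda+c\bar\lambda$. On $S$, conditions~(\ref{Gm}) read $v_L(a-1)\ge m$ and $v_L(c)\ge m/2$. Let $(a_0,c_0)$ be the pair of $\iota$. Then $a_0$ has trace zero, and $a_0\bar a_0-c_0\bar c_0$ is a unit.

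If the foot is not $o$, then $\iota$ does not fix it, so $v_L(a_0)=v_L(c_0)<0$. At a vertex of positive genus and depth $m$, choose $s\in p\Z_p$ with $v_L(sa_0)=m$. This is possible in the ramified case too, since $m$ and $v_L(a_0)$ are then odd. For $m>0$, the element $\sqrt{1+s^2\iota^2}+s\iota$ of $T_1$ lies in $S_m\setminus S_{m+1}$ and fixes $w$. For $m=0$ it acts on the Drinfeld curve as a non-trivial unipotent. In both cases the quotient is rational.

\emph{The foot $o$.} Vertices of depth $m\ge n$ give rational curves. Let $1\le m<n$ and $l=\lceil m/2\rceil$, so that $\Gamma(p^n)\subseteq S_{m+1}$. Now $a_0$ and $c_0$ are integral, and $T\cap S_m$ consists of the above elements with $v(s)\ge\max(l,\,m-v(a_0))$. If $v(a_0)<l$, a generator acts non-trivially and fixes $w$, so the quotient is rational. If $v(a_0)\ge l$, that is, if $\operatorname{tr}(\beta\iota)\equiv0$ modulo $p^l$, then $c_0$ is a unit and $T\cap S_m=T_l$. This group acts trivially for odd $m$, and through a group of order $p$ moving $w$ for even $m$. We say that such a vertex \emph{survives}. Its component is the one of generation $m$ in $\cA_n$.

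By~(\ref{Gm}), a vertex of depth $m$ determines $\beta$ modulo $p^l$. The $p^3-p$ successors of $o$ are evenly distributed among the $p^2-p$ conjugates of $\alpha$ modulo $p$, of which $p+1$ are orthogonal to $\iota$. So $(p+1)^2$ of them survive, in $p+1$ orbits. They meet the Drinfeld curve on eigenlines of matrices anticommuting with $\iota$, that is, where $x^{p+1}=-y^{p+1}$, or $U=0$. If a surviving vertex has odd depth, its $p^3$ successors survive and are fixed by $T_l$. If it has even depth, they are evenly distributed among the $p^2$ lifts of $\beta$. So $p^2$ of them survive, in $p$ orbits. This gives $\cA_n$.

The edge ending at a surviving vertex has index
\[
[S_m:T_l\,\Gamma(p^n)]=p^{(n-m)+2(n-l)-(n-l)}=p^{2n-m-l}.
\]
Dividing~(\ref{lengths}) by it and multiplying by the degree of $W$ gives the stated thickness.

\emph{Galois action.} We may assume that the model is stable, by enlarging $\cP$ and taking a quotient afterwards. The smallest field of stable reduction is then cut out by the action of inertia on the special fibre~\cite[10.4.44]{Liu}. The CM points with foot $o$ are canonical lifts. They are defined over the completion of $\Z_p^{\mathrm{ur}}$, and inertia acts on their Tate modules through $\chi$.

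Suppose that $\chi(\sigma)$ is congruent modulo $p^n$ to an element of $\Z_p^\times$. Then $\sigma$ fixes the images of all these points, since the Cartan subgroup contains the scalars. So it preserves each horizontal component, and fixes on it at least $p^2-p$, $p^3$ or $p^2$ points, according to the three types of component. In each case this exceeds $2g+2$, where $g$ is the genus, so $\sigma$ acts trivially there. On the vertical parts $\sigma$ acts through its action on $\zeta_{p^n}$, which is given by the norm of $\chi(\sigma)$. Hence the model is defined over $W$. No smaller ring will do, because some nodes have thickness $1$.
\end{proof}

\subsection{Stable model for $\Mb(\cP,\Gamma_\ns^+(p^n))$}

\begin{theo}\label{NS+}
The curve $\Mb(\cP,\Gamma^+_\ns(p^n))$ has a semistable model over $W$. Above each supersingular point lies one curve
\[
Y^2=X(X^{(p+1)/2}+1),
\]
carrying $(p+1)/2$ copies of $\cA_n$, with the thicknesses of Theorem~\ref{NS}.

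If $p\equiv-1\bmod4$, there is one vertical part $\Mb(\cP,\Ig(p^n)/\{\pm1\})$, met in nodes of thickness $1$.

If $p\equiv1\bmod4$, there are two vertical parts $\Mb(\cP,\Ig(p^n)/\mu_4)$, met in nodes of thickness $2$. The model then descends to the extension $W^+$ cut out by $\chi$ modulo $\mu_4(1+p^n\Z_{p^2})$, over which all thicknesses are halved.

Whenever the model is stable, $W$, respectively $W^+$, is the smallest extension of $\Z_p^{\mathrm{ur}}$ over which stable reduction holds.
\end{theo}

\begin{proof}
An element of determinant one of the normalizer, outside the Cartan subgroup, acts by $(U,V)\mapsto(-U,-V)$, as in~\cite{EP}. It permutes the $p+1$ trees freely, and $X=V^2$, $Y=UV$ are coordinates on the quotient. Its square is $-1$, so it fixes a line if and only if $p\equiv1\bmod4$, and then its eigenvalues have order $4$. This gives the vertical parts and their nodes.

Let $p\equiv1\bmod4$, and let $\chi(\sigma)$ be congruent to an element of order $4$. That element lies in $\Z_p^\times$, so $\sigma$ acts trivially on horizontal components by the previous proof. Its norm is $-1$. On the Igusa curves of a line $\ell$, it therefore acts as any matrix which is $-1$ on $\ell$ and $1$ on the quotient. The normalizer contains such a reflection, so $\sigma$ acts trivially on the vertical parts too. Minimality again follows from the presence of nodes of thickness $1$.
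\end{proof}

\subsection{Semistable models for $X_\ns(p^n)$ and $X_\ns^+(p^n)$}

For a supersingular elliptic curve $s$, put $e(s)=\frac12\#\mathrm{Aut}(s)$.

\begin{theo}\label{coarse}
Let $p\ge5$. The curves $X_\ns(p^n)$ and $X_\ns^+(p^n)$ have semistable models over $W$ whose vertical components are the coarse versions of those above. The thicknesses of their nodes above $s$ are multiplied by $e(s)$. The horizontal part above $s$ is as follows.
\begin{enumerate}
\item For $X_\ns(p^n)$ it is the curve $U^2=V^{(p+1)/e(s)}+1$, with $(p+1)/e(s)$ copies of $\cA_n$.
\item For $X_\ns^+(p^n)$ and $e(s)\ne2$ it is the curve $Y^2=X(X^{(p+1)/2e(s)}+1)$, with $(p+1)/2e(s)$ copies of $\cA_n$.
\item For $X_\ns^+(p^n)$ and $e(s)=2$ it is a projective line, with $(p+1)/2$ copies of the quotient of $\cA_n$ by an involution. This involution preserves the first curve. On each curve that it preserves it acts by $(w,z)\mapsto(-w,z)$, and it preserves exactly $p$ successors, those attached at $w=0$.
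\end{enumerate}
In the trees the thicknesses are those of Theorem~\ref{NS}, doubled in case $(3)$ at the nodes fixed by the involution.
\end{theo}

\begin{proof}
Take $\cP$ Galois and divide by its group. The tube above $s$ is divided by $\mathrm{Aut}(s)/\{\pm1\}$, where $\mathrm{Aut}(s)=\mu_{2e(s)}\subset D^\times$. This group fixes $\cB$ pointwise and acts on the Drinfeld curve by scalars, so $\zeta$ sends $(U,V)$ to $(U,\zeta^2V)$. In cases (1) and~(2) the trees are thus permuted freely.

In case~(3) take $\alpha\in\mathrm{Aut}(s)$ with $\alpha^2=-1$. Each tree is preserved by an element $(\beta,\alpha)$ with $\beta$ anticommuting with $\iota$, and that element fixes a CM point lying beyond the first vertex of the tree. In the coordinates at that point it acts by $(w,w')\mapsto(-w-\alpha w',w')$, hence by $(w,z)\mapsto(-w,z)$ on the curves along the ray. Each of the $p$ directions $w=0$ contains another fixed CM point with the same $\beta$, obtained by multiplying by an element of norm one of $L$. These directions survive and remain distinct modulo $T$. The description follows by induction on the depth, and the thicknesses from Remark~\ref{stable}.
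\end{proof}

\begin{rema}
The genera provide a test. The coarse curves $\Ig(25)/\mu_4$, $\Ig(49)/\{\pm1\}$ and $\Ig(121)/\{\pm1\}$ have genus $2$, $33$ and $250$. For $X_\ns^+(25)$, $X_\ns^+(49)$ and $X_\ns^+(121)$, Theorem~\ref{coarse} gives trees of curves of total genus
\[
2\cdot2+10=14,\qquad 33+4\cdot9=69,\qquad 250+1+2\cdot55+6\cdot25=511,
\]
in agreement with the genus formula of~\cite{Ba}.
\end{rema}

\end{document}
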